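\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\compP{{\textsf{P}}}
\def\compNP{{\textsf{NP}}}
\def\compEXPTIME{{\textsf{EXPTIME}}}
\def\algA{{\mathbf{A}}}
\def\algB{{\mathbf{B}}}
\def\algD{{\mathbf{D}}}
\def\algT{{\mathbf{T}}}
\def\zet{{\mathbb Z}}
\newcommand\tupl[1]{\overline{#1}}
\newcommand\gen[1]{\langle #1\rangle}
\DeclareMathOperator\Sg{Sg}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\TS{TS}
\let\phi\varphi
\let\epsilon\varepsilon

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Cube terms and the complexity of linear Maltsev conditions in finite idempotent algebras}
\author{Claude}
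\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix a finite set $M$ of equations, and ask whether a finite idempotent algebra,
given by its operation tables, has term operations that satisfy $M$. We call
this problem \emph{$M$-testing}. We study its complexity when $M$ is a
\emph{special} Maltsev condition, that is, a strong, linear and idempotent one.
The problem always lies in \compEXPTIME. It is known that it can be
\compEXPTIME-complete if one gives up either the idempotence of the
input~\cite{FV,Horowitz} or the linearity of the equations~\cite{FNV}.

With both restrictions in place, many conditions are tractable. Building
on~\cite{FV,Horowitz,VW}, Kazda and Valeriote~\cite{KV} proved that $M$-testing
is in \compP{} whenever $M$ is described by a path, and they conjectured that it
is in \compP{} for every special $M$. Kazda and Kompatscher~\cite{KK} confirmed
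this for cyclic loop conditions. These algorithms assemble global terms from
local ones, and that method is known to fail for minority terms~\cite{KOVZ} and
for symmetric terms~\cite{KK}. The best upper bound for minority terms has been
\compNP~\cite{KOVZ}. Rooney~\cite{Rooney} extended this bound to the strong
conditions that imply a cube term.

We show that the conjecture is false, and we determine exactly which special
conditions make it true when they are added as a hypothesis. If $M$ implies a
cube term, then $M$-testing is in \compP. This settles the case of minority
terms. If $M$ does not imply a cube term, then three more equations turn $M$ into
a special condition whose testing problem is \compEXPTIME-complete. The precise
statement is Theorem~\ref{thmMain}. There are also familiar counterexamples:
testing for a totally symmetric term of any fixed arity $m\geq3$ is
\compEXPTIME-complete (Theorem~\ref{thmTS}). Since $\compP\neq\compEXPTIME$,
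these results refute the conjecture unconditionally.

The algorithm rests on a solution of the \emph{subpower membership problem},
which asks whether a tuple lies in the subalgebra of $\algA^n$ generated by given
tuples. Willard asked if this problem is in \compP{} for every finite Maltsev
algebra (see~\cite{Kompatscher}), and Idziak, Markovi\'c, McKenzie, Valeriote and
Willard~\cite{IMMVW} asked the same for algebras with a cube term. In both cases
the problem was known to be in \compNP~\cite{Mayr,BMS}. Polynomial-time
algorithms were known for groups~\cite{FHL}, for supernilpotent Maltsev
algebras~\cite{Mayr}, in residually small varieties with a cube term~\cite{BMS},
and for some classes of 2-nilpotent Maltsev
algebras~\cite{Kompatscher,FKR,Wynne}, among others. Theorem~\ref{thmSMP} answers
both questions positively.

Our methods have several sources. The algorithm uses the compact representations
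of~\cite{BD,BIMMVW}, and its outline follows the Schreier--Sims algorithm for
permutation groups (see~\cite{FHL}). The new steps are
Lemmas~\ref{lemPrograms} and~\ref{lemNewIndex}. As in~\cite{FV,Horowitz,FNV}, our
hardness reductions hide a membership problem in an operation that behaves well
only when it is given the right extra argument. The difficulty is to keep linear
equations from being satisfied in some other way.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. The $i$-th entry of a tuple $x\in A^n$ is $x_i$, and
operations act on tuples coordinatewise. An input algebra $\algA$ has at least
two elements and a finite nonempty list of basic operations of positive arity.
Its size $\|\algA\|$ is the total number of entries in its operation tables. It is
\emph{idempotent} if all its operations satisfy $f(x,\dots,x)\approx x$. The
subuniverse generated by $X$ is denoted by $\Sg(X)$.

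For fixed $k$, subuniverses of $\algA^k$ can be generated in polynomial
time~\cite[Proposition~6.1]{FV}. Carrying out the same steps on longer tuples
gives the following.

\begin{observation}\label{obsLocal}
Fix $k$. Given $\algA$, $X\subseteq A^n$ and $I\subseteq[n]$ with $|I|\leq k$, we
can list in polynomial time all restrictions to $I$ of members of $\Sg(X)$,
together with one member of $\Sg(X)$ for each restriction.
\end{observation}

A \emph{strong Maltsev condition} $M$ is a finite set of equations in finitely
many operation symbols. An algebra \emph{satisfies} $M$ if the symbols can be
interpreted by term operations so that the equations hold. The condition is
\emph{linear} if each side of each equation is a variable or a single symbol
applied to variables. It is \emph{special} if it is linear and its equations
imply that all its symbols are idempotent.

A term $t$ is a \emph{cube term} if for each of its places it satisfies an
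equation $t(z_1,\dots,z_m)\approx x$, with all $z_i\in\{x,y\}$, that has $y$ in
this place. We say that $M$ \emph{implies a cube term} if the variety defined by
$M$ has one. For $k\geq2$, a \emph{$k$-edge term} is a $(k+1)$-ary term $e$ that
satisfies the $k$ equations
\begin{align*}
 e(y,y,x,x,\dots,x)&\approx x,\\
 e(y,x,y,x,\dots,x)&\approx x,\\
 e(x,\dots,x,y,x,\dots,x)&\approx x
 \qquad\text{($y$ in place $j+1$, for $j=3,\dots,k$).}
\end{align*}
We will use three results from the literature.

\begin{theorem}\label{thmKnown}\leavevmode
\begin{enumerate}[(a)]
\item \cite{BIMMVW} A variety has a cube term if and only if it has a $k$-edge
term for some $k\geq2$.
\item \cite[Theorem~3.3 and Lemma~2.1(5)]{KS} An idempotent variety without a
cube term contains an algebra with a nonempty proper subset $U$ such that each
basic operation has a place in which an argument from $U$ forces the value to lie
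in $U$.
\item \cite{Kozik} There is a finite algebra $\algB$ with finitely many basic
operations for which it is \compEXPTIME-complete to decide, given
$G\subseteq B^n$ and $h\in B^n$, whether $h\in\Sg(G)$.
\end{enumerate}
\end{theorem}

\section{Special Maltsev conditions and cube terms}

This section states the results and applies them to some well known conditions.
The algorithms are given in Section~\ref{secAlgorithm} and the reductions in
Section~\ref{secHardness}.

\subsection{Boolean models}

\begin{definition}
A \emph{Boolean model} of a special condition $M$ assigns to each symbol $s$ an
operation $f_s$ on $\{0,1\}$ so that the equations of $M$ hold and each $f_s$ is
bounded from below by one of its variables.
\end{definition}

By reordering the places of the symbols, we can always arrange that
$f_s(x_1,\dots,x_m)\geq x_1$. The next observation is known
(see~\cite{KS,Oprsal,Shriner}).

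\begin{observation}\label{obsBoolean}
A special condition has a Boolean model if and only if it does not imply a cube
term.
\end{observation}
\begin{proof}
In a Boolean model every term operation is bounded from below by a variable.
Setting $x=0$ and $y=1$ shows that no such operation is a cube term. Conversely,
take $U$ from Theorem~\ref{thmKnown}(b), and choose $a_0\notin U$ and $a_1\in U$.
Let $f_s(\epsilon_1,\dots,\epsilon_m)=1$ exactly when
$s(a_{\epsilon_1},\dots,a_{\epsilon_m})\in U$. Each $f_s$ is bounded from below by
a variable, and the equations carry over because they are linear.
\end{proof}

\subsection{The dichotomy}

\begin{theorem}\label{thmMain}
Let $M$ be a special Maltsev condition.
\begin{enumerate}[(a)]
\item If $M$ implies a cube term, then $M$-testing is in \compP. When the answer
is positive, tables of term operations that satisfy $M$ can be found in
polynomial time.
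\item If $M$ does not imply a cube term, then adding one symbol and three
equations to $M$ gives a special condition $N$ for which $N$-testing is
\compEXPTIME-complete.
\end{enumerate}
Hence $N$-testing is in \compP{} for all special $N\supseteq M$ if and only if
$M$ implies a cube term.
\end{theorem}

Part~(a) will follow from the proof of the next theorem. For this application it
matters that the algebra is part of the input.

\begin{theorem}\label{thmSMP}
Fix $k\geq2$. Given a finite algebra $\algA$ (not necessarily idempotent), the
table of a $k$-edge term operation of $\algA$, a set $X\subseteq A^n$ and a tuple
$x\in A^n$, one can decide whether $x\in\Sg(X)$ in time polynomial in
$\|\algA\|$, $n$ and $|X|$. In particular, the subpower membership problem of
every finite algebra with a cube term is in \compP.
\end{theorem}

\subsection{Examples}

\subsubsection{Minority}
The equations
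\[
 t(y,x,x)\approx t(x,y,x)\approx t(x,x,y)\approx y
\]
make $t$ a cube term. More generally, suppose that each equation of a special
condition has the form $s(z_1,\dots,z_m)\approx z$ for a variable $z$. If the
equations of each symbol are satisfied by a projection, then every algebra
satisfies the condition. Otherwise some symbol $s$ has, for each place $i$, an
equation with $z_i\neq z$. Renaming $z$ to $x$ and all other variables to $y$
shows that $s$ is a cube term.

\begin{corollary}
$M$-testing is in \compP{} for every special condition $M$ whose equations all
have the form $s(z_1,\dots,z_m)\approx z$. This includes having a minority term,
and having a minority-majority term in the sense of~\cite{KOVZ}.
\end{corollary}

\subsubsection{Totally symmetric terms}
The condition $\TS_m$ consists of $t(x,\dots,x)\approx x$ and the equations
\[
 t(x_1,\dots,x_m)\approx t(y_1,\dots,y_m)\qquad
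 \text{whenever }\{x_1,\dots,x_m\}=\{y_1,\dots,y_m\}.
\]
For $m=2$ it asks for a binary cyclic term, so $\TS_2$-testing is in
\compP~\cite{KK}.

\begin{theorem}\label{thmTS}
For every $m\geq3$, $\TS_m$-testing is \compEXPTIME-complete.
\end{theorem}

\subsubsection{Path conditions}
Let $P$ be an oriented path with $n\geq1$ edges, each solid or dashed. The
condition $M(P)$ of~\cite{KV} has binary symbols $s_0,\dots,s_n$, with
$s_0(x,y)\approx x$ and $s_n(x,y)\approx y$, and ternary symbols
$t_1,\dots,t_n$. It equates $t_i(x,x,y)$ and $t_i(x,y,y)$ with $s_{i-1}(x,y)$ and
$s_i(x,y)$, in this order if the $i$-th edge points forward and in the opposite
order otherwise. If the edge is solid, it also requires $t_i(x,y,x)\approx x$.

For $n=1$ this is a trivial condition (a dashed forward edge) or it asks for a
majority, Maltsev or Pixley term. The last three are cube terms. For $n\geq2$,
interpret $s_1,\dots,s_{n-1}$ as $x\vee y$ on $\{0,1\}$ and require
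$t_i(x,y,x)=x$ for all $i$. This determines the operations $t_i$. We have
$t_i(x,y,z)\geq x$ for $i<n$ and $t_n(x,y,z)\geq z$, so we get a Boolean model.

\begin{corollary}
Every special condition containing $M(P)$ can be tested in polynomial time if and
only if $P$ is a single edge other than a dashed forward one.
\end{corollary}

In particular, there are \compEXPTIME-complete special conditions that imply
congruence distributivity, and others that imply congruence 3-permutability.

\section{From generators to membership}\label{secAlgorithm}

In this section $k\geq2$ is fixed. Until Subsection~\ref{subBack}, we assume that
we are given $\algA$ together with the table of a $k$-edge term operation $e$.

\subsection{Indices and programs}

We begin with a variant of the auxiliary terms of~\cite{BIMMVW}.

\begin{lemma}\label{lemTerms}
We can compute in polynomial time the tables of a ternary term operation $p$ and
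a $(k+1)$-ary term operation $q$ such that, with $d(x,y)=p(x,x,y)$,
\begin{align}
 p(x,y,y)&=x,\label{eqP}\\
 d(x,d(x,y))&=d(x,y),\label{eqD}\\
 q(x,x,z_1,\dots,z_{k-1})&=x\quad\text{if at most one $z_i$ differs from $x$,}\label{eqQ1}\\
 q(x,d(x,y),y,\dots,y)&=y.\label{eqQ2}
\end{align}
\end{lemma}
\begin{proof}
Let $\nu=|A|!$, so that the $\nu$-th iterate $f$ of any map $A\to A$ satisfies
$f\circ f=f$. Obtain $p(x,y,z)$ from $e(y,z,x,\dots,x)$ by $\nu-1$ applications of
the map $w\mapsto e(x,w,x,\dots,x)$. Then~(\ref{eqP}) holds, and $d(x,\cdot)$ is
the $\nu$-th iterate of this map, which gives~(\ref{eqD}).

Obtain $s(x_1,\dots,x_k)$ from $x_1$ by $\nu$ applications of the map
$w\mapsto e(x_2,w,x_2,x_3,\dots,x_k)$. Then $s(y,x,\dots,x)=d(x,y)$, while $s$
returns $x$ when the single $y$ is in any other place. Put
\[
 q(x,x',z_1,\dots,z_{k-1})=
 e\bigl(d(x,z_1),\,s(z_1,\dots,z_{k-1},x),\,x',\,z_2,\dots,z_{k-1}\bigr).
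\]
Equation~(\ref{eqQ1}) follows from the first edge equation if the exceptional
argument is $z_1$, and from the $(i+1)$-st if it is $z_i$ with $i\geq2$.
Equation~(\ref{eqQ2}) follows from the second edge equation. The iterates are
computed by repeated squaring.
\end{proof}

Both $p$ and $q$ are idempotent. For a set $Y$ of tuples, $\gen Y$ denotes the
closure of $Y$ under $p$ and $q$. We say that $x\in A^n$ is \emph{locally in}
$Y\subseteq A^n$ if for each $I\subseteq[n]$ with $|I|\leq k-1$, some member of
$Y$ agrees with $x$ on $I$.

\begin{definition}
An \emph{index} is a triple $(i,a,c)\in[n]\times A^2$. A pair $(u,v)$ of tuples
from $A^n$ \emph{witnesses} this index if $u$ and $v$ agree on $[i-1]$, $u_i=a$
and $d(a,v_i)=c$. A set witnesses an index if some pair of its members does.
\end{definition}

Witnesses can be moved around by using~(\ref{eqP}) and~(\ref{eqD}):

\begin{observation}\label{obsMove}
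Let $(u,v)$ witness $(i,a,c)$, let $g\in A^n$ have $g_i=a$, and put
$h=p(g,u,v)$. Then $h$ agrees with $g$ on $[i-1]$, we have $h_i=c$, and $(g,h)$
witnesses $(i,a,c)$.
\end{observation}

\begin{definition}
A \emph{program over $Y\subseteq A^n$} is a sequence of instructions that act on
registers, each of which holds a member of $A^n$. An instruction either loads a
specified member of $Y$ into a register, or applies $p$ or $q$ to specified
registers and stores the result in a register. Let $Z(Y)$ be the set of tuples
computed by programs over $Y$ that use $k+1$ registers, have at most $6n^{k-1}$
instructions, and never read a register before writing to it.
\end{definition}

Clearly $Y\subseteq Z(Y)\subseteq\gen Y$. The next lemma is the generation
argument of~\cite{BIMMVW}, arranged so that the number of registers depends only
on $k$.

\begin{lemma}[Sifting]\label{lemSift}
Given $Y\subseteq A^n$ and a tuple $x$ that is locally in $Y$, we can find in
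polynomial time a tuple $g\in Z(Y)$ such that either $g=x$, or $(g,x)$ witnesses
an index that $Y$ does not witness.
\end{lemma}
\begin{proof}
Call a tuple $z$ \emph{correct} at $j$ if $z_j=x_j$. Load any $g\in Y$ and proceed
in rounds $i=1,\dots,n$. At the start of round $i$, the tuple $g$ is correct on
$[i-1]$, so $(g,x)$ witnesses $(i,g_i,d(g_i,x_i))$. If $Y$ does not witness this
index, we stop. Otherwise we load a witness $(u,v)$ and compute $h=p(g,u,v)$. We
keep $g$ and $h$ in two registers. By Observation~\ref{obsMove},
(\ref{eqQ1}) and~(\ref{eqQ2}), the tuple $q(g,h,z^1,\dots,z^{k-1})$ is
\begin{itemize}
\item correct at $j<i$ if at most one of $z^1,\dots,z^{k-1}$ is incorrect at $j$, and
\item correct at $i$ if all of $z^1,\dots,z^{k-1}$ are correct at $i$.
\end{itemize}

\emph{Claim.} Let $0\leq r\leq k-2$ and $I,J\subseteq[i-1]$ with $|I|\leq r$.
Suppose that the registers hold, besides $g$ and $h$, tuples $z^1,\dots,z^r$ that
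are all correct on $J\cup\{i\}$, and that at each $j\in I$ at most one of them is
incorrect. Then a tuple correct on $I\cup J\cup\{i\}$ can be computed by at most
$2n^{k-2-r}$ instructions that write only to $k-1-r$ further registers.

We use downward induction on $r$. Load a tuple $z\in Y$ that is correct on
$I\cup\{i\}$. If $r=k-2$, it is enough to replace $z$ by
$q(g,h,z^1,\dots,z^r,z)$. If $r<k-2$, we improve $z$ one coordinate at a time.
Suppose that $z$ is correct on $I\cup J'\cup\{i\}$ for some $J'\subseteq J$, and
let $j\in J\setminus J'$. The tuples $z^1,\dots,z^r,z$ are all correct on
$J'\cup\{i\}$. At each member of $I$ at most one of them is incorrect, and at $j$
only $z$ can be incorrect. The claim for $r+1$, applied to the sets $I\cup\{j\}$
and $J'$, gives a tuple correct on $I\cup J'\cup\{j,i\}$. This tuple becomes the
new $z$, and the register of the old $z$ is released. In total we use at most
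$1+(n-1)\cdot2n^{k-3-r}\leq2n^{k-2-r}$ instructions, which proves the claim.

The case $r=0$, $I=\emptyset$, $J=[i-1]$ gives a tuple correct on $[i]$, which is
the $g$ of the next round. If all rounds are completed, then $g=x$. The whole
program uses $k+1$ registers and at most $1+n(3+2n^{k-2})\leq6n^{k-1}$
instructions, and each instruction is found by searching through $Y$ or $Y^2$.
\end{proof}

Put $\beta(n)=(n|A|)^{k-1}+n|A|^2$. The following consequence is in the spirit of
the learning algorithm of~\cite{IMMVW}. Note that it does not require a
membership test for $\gen X$.

\begin{lemma}[Thinning]\label{lemThin}
Given $X\subseteq A^n$, we can find in polynomial time a subset $X'\subseteq X$
with $\gen{X'}=\gen X$ and $|X'|\leq\beta(n)$.
\end{lemma}
\begin{proof}
Start with a set $X'\subseteq X$ of at most $(n|A|)^{k-1}$ tuples such that every
member of $X$ is locally in $X'$, and let $Y=X'$. For each $x\in X$ in turn, apply
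Lemma~\ref{lemSift} to $Y$ and $x$. If it returns $g\neq x$, add $x$ to $X'$ and
add both $g$ and $x$ to $Y$. We always have $Y\subseteq\gen{X'}$, so in both cases
$x\in\gen{X'}$ afterwards. Each addition makes $Y$ witness a further index, so
there are at most $n|A|^2$ additions.
\end{proof}

\subsection{Running all programs at once}

The set $Z(Y)$ can be exponentially large. We can nevertheless find generators
for the part of it that satisfies a given local requirement. The idea is to regard
a program as a tuple over $A$ and to thin sets of programs. This resembles the
way in which bases are maintained in the equivalence test for probabilistic
automata~\cite{Tzeng}.

A \emph{constraint} is a set $K=\{x\in A^n\colon(x_{j_1},x_{j_2})\in K_0\}$, given
by $j_1,j_2\in[n]$ (possibly equal) and $K_0\subseteq A^2$. A map
$\phi\colon(A^n)^r\to A^n$ is \emph{coordinatewise} if it acts in each coordinate
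$j$ by a map $\phi_j\colon A^r\to A$. It is given by the tables of the maps
$\phi_j$.

\begin{lemma}\label{lemPrograms}
Given a nonempty $Y\subseteq A^n$, an $r$-ary coordinatewise map $\phi$ and a
constraint $K$, we can compute, in time polynomial in $n$, $|Y|$ and $|A|^r$, a
set $X$ such that
\[
 X\subseteq\phi(\gen Y^r)\cap K\qquad\text{and}\qquad
 \phi(Z(Y)^r)\cap K\subseteq\gen X.
\]
\end{lemma}
\begin{proof}
Consider all programs over $Y$ with $m=r+k+1$ registers. The \emph{output} of
such a program is the value of $\phi$ on the final contents of the first $r$
registers. Fix $y\in Y$. If all registers initially hold $y$, then every output
lies in $\phi(\gen Y^r)$. Moreover, every member of $\phi(Z(Y)^r)$ is the output
of a program of length at most $L=r(6n^{k-1}+1)$: compute the $r$ arguments in
turn in the last $k+1$ registers, and copy each of them to its place using the
idempotence of $p$.

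In coordinate $j$, an instruction $\iota$ acts on the registers by a map
$\iota_j\colon A^m\to A^m$. Define the \emph{table} of a program $\pi$ to be the
tuple $T_\pi\in A^{[n]\times A^m}$ in which $T_\pi(j,\tupl a)$ is the $j$-th entry
of the output when the $j$-th entries of the registers are initially $\tupl a$.
If $\iota\pi$ denotes $\iota$ followed by $\pi$, then
\[
 T_{\iota\pi}=\iota^*(T_\pi),\qquad\text{where}\quad
 \iota^*(T)(j,\tupl a)=T(j,\iota_j(\tupl a)).
\]
Each entry of $\iota^*(T)$ is a prescribed entry of $T$. Hence $\iota^*$ commutes
with the coordinatewise action of $p$ and $q$ on $A^{[n]\times A^m}$.

A \emph{state} is a pair $\alpha=(\tupl a,\tupl b)\in(A^m)^2$, and we put
$\iota\alpha=(\iota_{j_1}(\tupl a),\iota_{j_2}(\tupl b))$. Let
$\mathcal T(l,\alpha)$ be the set of tables $T$ of programs of length at most $l$
for which $(T(j_1,\tupl a),T(j_2,\tupl b))\in K_0$. Splitting off the first
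instruction gives
\[
 \mathcal T(l+1,\alpha)=\mathcal T(0,\alpha)\cup
 \bigcup_\iota\iota^*\bigl(\mathcal T(l,\iota\alpha)\bigr).
\]
We compute smaller sets by the same recursion. Let
$\mathcal U(0,\alpha)=\mathcal T(0,\alpha)$, which has at most one member, and let
$\mathcal U(l+1,\alpha)$ be the result of applying Lemma~\ref{lemThin} to
\[
 \mathcal U(0,\alpha)\cup\bigcup_\iota\iota^*\bigl(\mathcal U(l,\iota\alpha)\bigr).
\]
Since each $\iota^*$ commutes with $p$ and $q$, induction on $l$ gives
\[
 \mathcal U(l,\alpha)\subseteq\mathcal T(l,\alpha)\subseteq\gen{\mathcal U(l,\alpha)}.
\]

Write $\tupl y_j=(y_j,\dots,y_j)\in A^m$ and
$\alpha_0=(\tupl y_{j_1},\tupl y_{j_2})$. The map
$T\mapsto(T(j,\tupl y_j))_{j\in[n]}$ also commutes with $p$ and $q$. It sends
$\mathcal T(L,\alpha_0)$ onto the set of those outputs of programs of length at
most $L$, started with $y$ in all registers, that lie in $K$. So we can take $X$
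to be the image of $\mathcal U(L,\alpha_0)$.

There are $|A|^{2m}$ states and at most $m|Y|+m^4+m^{k+2}$ instructions. A table
has $n|A|^m$ entries, and each $\mathcal U(l,\alpha)$ has at most $\beta(n|A|^m)$
members. These quantities and $L$ are all polynomial in $n$, $|Y|$ and $|A|^r$.
\end{proof}

\subsection{Finding the missing indices}

\begin{lemma}\label{lemNewIndex}
Let $W\subseteq A^n$ be nonempty, and suppose that every member of $R=\Sg(W)$ is
locally in $W$. In time polynomial in $\|\algA\|$, $n$ and $|W|$, we can find a
pair of members of $R$ that witnesses an index not witnessed by $W$, or determine
that there is no such pair.
\end{lemma}
\begin{proof}
Call an index \emph{old} if $W$ witnesses it, and \emph{new} otherwise. Let
$\Omega_0$ consist of $p$, $q$ and the basic operations of $\algA$, and let
$\Omega_j=\{p,q\}$ for $j\geq1$. For $0\leq j<n$ and $b\in W$ we will construct a
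set $Y_{j,b}\subseteq R$. Denoting its closure under $\Omega_j$ by $S_{j,b}$, we
require the following.
\begin{enumerate}[(i)]
\item The tuple $b$ lies in $Y_{j,b}$, and all members of $S_{j,b}$ agree with $b$
on $[j]$.
\item Every member of $S_{j,b}$ is locally in $Y_{j,b}$.
\item Every old index witnessed by $S_{j,b}$ is witnessed by $Y_{j,b}$.
\item Let $j\geq1$ and $b'\in W$, let $f\in\Omega_{j-1}$ be $r$-ary, and let
$g,x^1,\dots,x^r\in Z(Y_{j-1,b'})$. If $p(b,g,f(x^1,\dots,x^r))$ agrees with $b$
at $j$, then it lies in $S_{j,b}$.
\end{enumerate}

Take $Y_{0,b}=W$, so that $S_{0,b}=R$. Now let $j\geq1$. For each $b'\in W$ and
$f\in\Omega_{j-1}$, apply Lemma~\ref{lemPrograms} to $Y_{j-1,b'}$, the map
\[
 (g,x^1,\dots,x^r)\mapsto p(b,g,f(x^1,\dots,x^r)),
\]
and the constraint $\{x\colon x_j=b_j\}$. Each tuple that we obtain satisfies the
constraint and has the form $p(b,u,v)$ with $u,v\in S_{j-1,b'}$. By~(i)
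and~(\ref{eqP}), it is a member of $R$ that agrees with $b$ on $[j]$. Thin the
union of the resulting sets by Lemma~\ref{lemThin} and add $b$. Then enlarge this
set $Y$ by the following steps for as long as one of them applies.
\begin{itemize}
\item If some member of $\gen Y$ is not locally in $Y$, add one such member. It
can be found by Observation~\ref{obsLocal} for the algebra $(A;p,q)$.
\item If $Y$ does not witness an old index $(i,a,c)$ with $i>j$, although some
$y\in Y$ has $y_i=a$, add $p(y,u,v)$, where $u,v\in W$ witness this index.
\end{itemize}
The first step provides a further restriction to a set of at most $k-1$
coordinates, and the second a further index (Observation~\ref{obsMove}). So there
are at most $\beta(n)$ steps. Let $Y_{j,b}$ be the final set.

Both steps add members of $R$ that agree with $b$ on $[j]$, so~(i) follows from
the idempotence of $p$ and $q$. Properties~(ii) and~(iv) hold by construction.
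For~(iii), let $S_{j,b}$ witness an old index $(i,a,c)$. If $i\leq j$, then
$a=c=b_i$ and $(b,b)$ is a witness. If $i>j$, then by~(ii) some $y\in Y_{j,b}$ has
$y_i=a$, and $Y_{j,b}$ witnesses the index because the second step no longer
applies. As $|Y_{j,b}|\leq2\beta(n)+1$ for all $j\geq1$, the whole construction
takes polynomial time.

The algorithm now searches the sets $Y_{j,b}$ for a witness of a new index. It
remains to show that the search succeeds whenever $R$ witnesses a new index. In
that case, choose $j<n$ as large as possible so that some $S=S_{j,b'}$ witnesses a
new index, and write $Y=Y_{j,b'}$.

We claim that some new index is witnessed by a pair of the form
\begin{equation}\label{eqPair}
 (g,f(x^1,\dots,x^r)),\qquad f\in\Omega_j,\quad g,x^1,\dots,x^r\in Z(Y).
\end{equation}
If $Z(Y)$ is closed under $\Omega_j$, then $Z(Y)=S$, and every pair of members of
$S$ has this form because $p$ is idempotent. Otherwise some
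$x=f(x^1,\dots,x^r)$ as in~(\ref{eqPair}) lies in $S\setminus Z(Y)$. By~(ii) and
Lemma~\ref{lemSift}, there is $g\in Z(Y)$ such that $(g,x)$ witnesses an index
that $Y$ does not witness. This index is new by~(iii), and the claim follows.

Let $(g,x)$ be a pair of the form~(\ref{eqPair}) that witnesses a new index
$(i,a,c)$. Suppose that $i>j+1$, so that $j+1<n$. Since $g$ is locally in $W$,
there is $b\in W$ with $b_i=a$. By Observation~\ref{obsMove}, the tuple
$h=p(b,g,x)$ agrees with $b$ at $j+1$, and $(b,h)$ witnesses $(i,a,c)$. By~(i)
and~(iv), both $b$ and $h$ lie in $S_{j+1,b}$, contrary to the choice of $j$.

Thus $i\leq j+1$, and all members of $Y$ agree on $[i-1]$. By~(ii) there are
$u,v\in Y$ with $u_i=g_i$ and $v_i=x_i$. This pair witnesses the new index
$(i,a,c)$, so the search succeeds.
\end{proof}

\begin{lemma}\label{lemRepresentation}
Given a nonempty $X\subseteq A^n$, we can compute in polynomial time a subset $W$
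of $R=\Sg(X)$ such that every member of $R$ is locally in $W$ and every index
witnessed by $R$ is witnessed by $W$. For this set we have $Z(W)=R$.
\end{lemma}
\begin{proof}
Use Observation~\ref{obsLocal} to enlarge $X$ to a set $W\subseteq R$ with the
first property. Then keep adding pairs found by Lemma~\ref{lemNewIndex}. This can
happen at most $n|A|^2$ times. For the final $W$ and any $x\in R$,
Lemma~\ref{lemSift} must return $g=x$, since $g$ also lies in $R$. Hence $Z(W)=R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmSMP}]
We may assume that $X\neq\emptyset$. Compute $W$ by
Lemma~\ref{lemRepresentation}. Then $x\in\Sg(X)$ if and only if $x$ is locally in
$W$ and Lemma~\ref{lemSift} returns $g=x$. The last statement of the theorem
follows by Theorem~\ref{thmKnown}(a).
\end{proof}

\subsection{Back to Maltsev conditions}\label{subBack}

An instance of $M$-testing does not come with an edge term, so we have to find
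one. The next lemma is a constructive form of a theorem of
Horowitz~\cite{Horowitz}; compare~\cite{KOVZ,Rooney}. We include the proof for
completeness.

\begin{lemma}\label{lemEdge}
Given a finite idempotent algebra $\algA$, we can compute in polynomial time the
table of a $k$-edge term operation of $\algA$, or determine that there is none.
\end{lemma}
\begin{proof}
Let $\rho_j(x,y)$ be the list of arguments in the $j$-th edge equation. Say that
an operation $t$ \emph{meets} $(j,a,b)$ if $t(\rho_j(a,b))=a$. We describe
procedures $E_0,\dots,E_k$. Given pairs $(a_i,b_i)\in A^2$ for $i>j$, the
procedure $E_j$ finds a term operation that satisfies the first $j$ edge equations
and meets $(i,a_i,b_i)$ for all $i>j$.

The $(k+1)$-ary term operations form the subuniverse of $\algA^{A^{k+1}}$
generated by the projections, so $E_0$ is provided by
Observation~\ref{obsLocal}. If a call of $E_0$ ever fails, there is no $k$-edge
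term.

For $j\geq1$, obtain $t$ from $E_{j-1}$, using an arbitrary pair as $(a_j,b_j)$.
Then do the following for each $(a,b)\in A^2$. Obtain $t'$ from $E_{j-1}$ with
$(a_j,b_j)=(a,t(\rho_j(a,b)))$, and replace $t$ by $t''=t'(u_1,\dots,u_{k+1})$,
where
\[
 u_{j+1}=t(x_1,\dots,x_{k+1}),\qquad
 u_1=t(\rho_j(x_{4-j},x_1))\ \text{ if }j\leq2,
\]
and $u_l=x_l$ in all other cases. If $i\neq j$ and $t$ meets $(i,a',b')$, then
$(u_1,\dots,u_{k+1})$ maps $\rho_i(a',b')$ to itself. So $t''$ inherits from $t$
and $t'$ all the requirements with $i\neq j$. Moreover,
\[
 t''(\rho_j(x,y))=t'\bigl(\rho_j(x,t(\rho_j(x,y)))\bigr).
\]
Hence $t''$ meets $(j,a,b)$ and, by idempotence, every $(j,a',b')$ that $t$ meets.
The procedure $E_k$ returns an edge operation after at most $(|A|^2+1)^k$ calls of
$E_0$. All operations are stored as tables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}(a)]
By Theorem~\ref{thmKnown}(a), $M$ implies a $k$-edge term for some $k$. Given
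$\algA$, apply Lemma~\ref{lemEdge}, and reject if there is no such term.

Let the symbols of $M$ have arities $m_1,\dots,m_l$, and put
$n=\sum_i|A|^{m_i}$. The lists of tables of $l$ term operations with these
arities form a subuniverse $R_0$ of $\algA^n$. Since $\algA$ is idempotent, $R_0$
is generated by the $m_1\cdots m_l$ lists of projections. An equation between two
variables is either trivial or false in $\algA$, so we may assume that $M$ has
none. For each assignment of elements to its variables, any other linear equation
says that two coordinates are equal or that one coordinate has a given value. Thus
the solutions of $M$ form the set $R_0\cap K_1\cap\dots\cap K_w$ for polynomially
many constraints $K_i$. Each $K_i$ is a subuniverse, again by idempotence.

Suppose that we have generators of $R_{i-1}=R_0\cap K_1\cap\dots\cap K_{i-1}$.
Lemma~\ref{lemRepresentation} gives $W$ with $Z(W)=R_{i-1}$.
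Lemma~\ref{lemPrograms}, applied to $W$, the identity map and $K_i$, gives a set
$X$ with $X\subseteq R_i\subseteq\gen X$. If $X$ is empty, we reject. Otherwise
Lemma~\ref{lemThin} gives at most $\beta(n)$ generators of $R_i$, and we continue.
Any generator of $R_w$ is a list of tables of term operations that satisfy $M$.
\end{proof}

\section{From membership to hardness}\label{secHardness}

For a fixed strong condition, we can list all term operations of the relevant
arities and try all their combinations in exponential time. So only the hardness
claims of Theorems~\ref{thmMain}(b) and~\ref{thmTS} need proof. Both come from one
construction.

\subsection{Guarded operations}

Let $N$ be a special condition with a Boolean model in which
$f_s(x_1,\dots,x_m)\geq x_1$ for each symbol $s$. For a finite set $D$ and
$\tupl x\in D^m$, let $\supp_s(\tupl x)\subseteq D$ be the set of coordinates on
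which the function
\[
 \{0,1\}^D\to\{0,1\},\qquad\alpha\mapsto f_s(\alpha(x_1),\dots,\alpha(x_m))
\]
depends. This function is $0$ at $\alpha=0$ and $1$ at the indicator of $x_1$, so
$x_1\in\supp_s(\tupl x)\subseteq\{x_1,\dots,x_m\}$.

\begin{observation}\label{obsSupport}
Let $\chi$ be a map into $D$, defined on all the sets $\supp_s(\tupl x)$, with
$\chi(\{a\})=a$ for all $a\in D$. Then the operations
$s(\tupl x)=\chi(\supp_s(\tupl x))$ satisfy $N$.
\end{observation}
\begin{proof}
Under any assignment of members of $D$ to the variables, the two sides of an
equation of $N$ give the same function on $\{0,1\}^D$. A side that is a variable
with value $a$ gives $\alpha\mapsto\alpha(a)$, which depends only on $a$.
\end{proof}

Choose an element $\bot\in D$ and let $\chi(S)=\bot$ whenever $|S|\geq2$. We call
the resulting operations $s^\flat$ \emph{flat}. They satisfy $N$, and
$s^\flat(\tupl x)\in\{x_1,\bot\}$.

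\begin{definition}
A \emph{gadget} for $N$ consists of a finite set $C$, an equivalence $\theta$ on
$C$, and two operations $s^0,s^1$ on $C$ for each symbol $s$ of $N$. We require
that $s^0$ and $s^1$ preserve $\theta$ and induce the same operation on
$C/\theta$, and that the operations $s^0$ satisfy $N$.
\end{definition}

Fix a gadget and the algebra $\algB$ from Theorem~\ref{thmKnown}(c). Extend the
operations of $\algB$ to $B_\bot=B\cup\{\bot\}$ so that they return the new
element $\bot$ whenever it is among their arguments. Given $G\subseteq B^n$ and
$h\in B^n$, we define an algebra $\algA$ on
\[
 A=C\times[n]\times B_\bot.
\]
Write the components of $x\in A$ as $(x^C,x^I,x^B)$, and write $x\sim y$ if
$(x^C,y^C)\in\theta$. We use flat operations on $B_\bot$ and on $[n]$, where $n$
plays the role of $\bot$. The basic operations of $\algA$ are of three kinds.
\begin{itemize}
\item For each $g\in G$, let $\hat g(x,y)$ be $x$ if $x\sim y$, and
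$(x^C,x^I,g_{x^I})$ otherwise.
\item For each basic operation $f$ of $\algB$, let $\hat f(x,y,\tupl z)$ be $x$ if
$x\sim y$, and $(x^C,x^I,f(\tupl z^B))$ otherwise.
\item For each $m$-ary symbol $s$ of $N$, let
\[
 \hat s(x_1,\dots,x_m,z_1,\dots,z_m)=
 \bigl(s^\epsilon(\tupl x^C),\,s^\flat(\tupl x^I),\,s^\flat(\tupl x^B)\bigr),
\]
where $\epsilon=0$ if $z_l^B=h_{x_1^I}$ for every $l$ with $x_l\not\sim x_1$, and
$\epsilon=1$ otherwise. We call $x_1,\dots,x_m$ the \emph{main arguments}.
\end{itemize}
This algebra is idempotent. Its arities are bounded by a constant, so its tables
can be written down in polynomial time. Operations of the first two kinds keep the
$C$-component of their first argument.

\begin{lemma}\label{lemYes}
If $h\in\Sg(G)$, then $\algA$ satisfies $N$.
\end{lemma}
\begin{proof}
For each $w\in\Sg(G)$ there is a binary term $\kappa_w$ of $\algA$ with
$\kappa_w(x,y)^B=w_{x^I}$ whenever $x\not\sim y$. Indeed, take $\kappa_g=\hat g$
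for $g\in G$, and for $w=f(w^1,\dots,w^r)$ take
$\hat f(x,y,\kappa_{w^1}(x,y),\dots,\kappa_{w^r}(x,y))$. In the term
\[
 \hat s(x_1,\dots,x_m,\kappa_h(x_1,x_1),\dots,\kappa_h(x_1,x_m))
\]
we therefore always have $\epsilon=0$. These terms act as $s^0$, $s^\flat$ and
$s^\flat$ on the three components, so they satisfy $N$.
\end{proof}

For the converse we work in $\algA^n$. A \emph{thread} is a tuple $u\in A^n$ such
that $u_1\sim\dots\sim u_n$, $u_i^I=i$ for all $i$, and the tuple
$u^B=(u_1^B,\dots,u_n^B)$ lies in $\Sg(G)$ or has an entry $\bot$. The
\emph{class} of $u$ is the common $\theta$-class of the elements $u_i^C$. Each
$c\in C$ gives a thread $\tilde c$ with entries $\tilde c_i=(c,i,\bot)$.

\begin{lemma}\label{lemThreads}
The threads form a subuniverse of $\algA^n$. Suppose that $h\notin\Sg(G)$ and that
$\hat s$ is applied to threads. If the main arguments do not all have the same
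class, then $\epsilon=1$ in at least one coordinate.
\end{lemma}
\begin{proof}
Two threads are $\sim$-related in all coordinates or in none. So $\hat g$ and
$\hat f$ use the same clause of their definition in every coordinate, and hence
preserve threads. The operation $\hat s$ preserves the first requirement on a
thread by the definition of a gadget, and the second by idempotence. It preserves
the third because the $B$-part of the result is that of the first argument,
possibly with some entries replaced by $\bot$.

If the $l$-th main argument has a different class from the first, consider the
thread $z$ substituted for $z_l$. Since $h\notin\Sg(G)$, we have $z_i^B\neq h_i$
for some $i$, and $\epsilon=1$ in coordinate $i$.
\end{proof}

It remains to choose gadgets in which the effect of $s^1$ on a single coordinate
cannot be undone.

\subsection{A gadget for totally symmetric terms}

\begin{proof}[Proof of Theorem~\ref{thmTS}]
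Disjunction is a Boolean model of $\TS_m$. Let $C=\{+,-,0,0'\}$, and let $\theta$
identify only $0$ and $0'$. We refer to the three classes as the \emph{signs} $+$,
$-$ and $0$. If both $+$ and $-$ occur in $\tupl x$, let $t^0(\tupl x)=0$. If
exactly one of them occurs, let it be the value. If neither occurs, let the value
be $0'$ if $0'$ occurs, and $0$ otherwise. Let $t^1$ agree with $t^0$, except that
it returns $0'$ on the tuples with one entry $+$ and $m-1$ entries $-$. This is a
gadget. By Lemma~\ref{lemYes}, we only need to show that $\algA$ does not satisfy
$\TS_m$ when $h\notin\Sg(G)$.

Let $\tau$ be an $m$-ary term of $\algA$. For $l\in[m]$, let $u^l$ be the thread
obtained by evaluating $\tau$ with $\tilde+$ in place $l$ and $\tilde-$ in the
other places. Define $v^l$ in the same way with $+$ and $-$ exchanged. We claim:
\begin{enumerate}[(i)]
\item If some $u^l$ has sign $+$, then all the others have sign $-$.
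\item If all $u^l$ have sign $0$, then $0'$ occurs in one of them.
\item If some $v^l$ has sign $-$, then all the others have sign $+$.
\item If all $v^l$ have sign $0$, then $0'$ occurs in none of them.
\end{enumerate}
We use induction on $\tau$. The claims hold for variables, and are preserved by
$\hat g$ and $\hat f$. So let $\tau=\hat t(\tau_1,\dots,\tau_m,\dots)$. Form the
$m\times m$ matrix whose $j$-th column lists the signs of the threads
$u^1,\dots,u^m$ belonging to $\tau_j$. The sign of the thread $u^l$ belonging to
$\tau$ is determined by row $l$.

If this sign is $+$, then row $l$ contains $+$ but not $-$. By~(i) for the
columns, each other row contains $-$ but not $+$. This proves~(i).

Now suppose that all rows give the sign $0$. If the matrix contains no $+$, then
it contains no $-$ either. By~(ii) for $\tau_1$, the element $0'$ occurs in a
thread of the first column, and it persists in the result. If the matrix contains
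$+$, then the column of this entry shows that no row is zero, so every row
contains $+$. A column contains at most one $+$, and its other entries are then
$-$. Hence each row has one entry $+$ and $m-1$ entries $-$. By
Lemma~\ref{lemThreads}, $t^1$ is used in some coordinate, where it produces $0'$.
This proves~(ii).

Exchanging $+$ and $-$ proves~(iii), and leaves two cases for~(iv). Either all
signs in the matrix are $0$, and by induction $0'$ occurs in no main argument, or
each row has one entry $-$ and $m-1\geq2$ entries $+$. In both cases $t^0$ and
$t^1$ return $0$. This finishes the induction.

If $\tau$ were totally symmetric, all the threads $u^l$ and $v^l$ would be equal.
By~(i) and~(iii) their sign would be $0$, and then~(ii) would contradict~(iv).
\end{proof}

\subsection{A gadget for any condition without a cube term}

Let $M$ be a special condition that does not imply a cube term, and fix a Boolean
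model of $M$ (Observation~\ref{obsBoolean}). Choose a prime $r$ larger than all
arities in $M$, and a prime $\ell>2r$. Let $N$ consist of $M$ and the following
equations for a new $(\ell+1)$-ary symbol $t$, where the semicolon is only for
readability:
\begin{align}
 t(x;x,\dots,x)&\approx x,\label{eqT1}\\
 t(x;y_1,y_2,\dots,y_\ell)&\approx t(x;y_2,\dots,y_\ell,y_1),\label{eqT2}\\
 t(x_1;x_1,x_2,\dots,x_r,y,\dots,y)&\approx
 t(x_2;x_2,\dots,x_r,x_1,y,\dots,y).\label{eqT3}
\end{align}
Interpreting $t$ as disjunction extends the Boolean model to $N$.

For $a\in\{r,\ell\}$ let $D_a=\zet_a\cup\{*\}$. The \emph{shift} of $D_a$ adds $1$
to the members of $\zet_a$ and fixes $*$. Since $a$ is prime, $\zet_a$ acts freely
on the sets $S\subseteq D_a$ with $\emptyset\neq S\cap\zet_a\neq\zet_a$. We can
therefore choose elements $\chi_a(S)\in S\cap\zet_a$ so that $\chi_a$ commutes
with the shift. Put also $\chi_a(\{*\})=*$. Observation~\ref{obsSupport}
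interprets the symbols of $M$ on $D_a$. These operations commute with the shift,
and their value lies in $\zet_a$ whenever their first argument does.

We obtain algebras $\algT$ on $D_r$ and $\algD$ on $D_\ell$ by interpreting $t$ as
follows:
\begin{align*}
 t^{\algT}(x;\tupl y)&=\begin{cases}
 v&\text{if $v$ fills more than half, but not all, of $\tupl y$,}\\
 x&\text{if there is no such $v$,}\end{cases}\\
 t^{\algD}(x;\tupl y)&=\begin{cases}
 \chi_\ell(\{x,y_1,\dots,y_\ell\})&\text{if }\zet_\ell\not\subseteq\{x,y_1,\dots,y_\ell\},\\
 x&\text{otherwise.}\end{cases}
\end{align*}
Both operations commute with the shift and satisfy~(\ref{eqT1})
and~(\ref{eqT2}). In $\algT$, both sides of~(\ref{eqT3}) equal $y$, because
$\ell-r>\ell/2$. In $\algD$, they both equal $\chi_\ell(\{x_1,\dots,x_r,y\})$,
because $r+1<\ell$. So $\algT$ and $\algD$ satisfy the equations of $N$. Note that
$t^{\algD}$ also has its value in $\zet_\ell$ whenever its first argument does.

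Write $\tupl*=(*,\dots,*)\in D_r^\ell$ and let
\[
 C=\{(w,\delta)\in D_r^\ell\times D_\ell\colon w=\tupl*\text{ or }\delta=*\}.
\]
We call $w$ the \emph{top} and $\delta$ the \emph{tag} of $(w,\delta)$. Let
$\theta$ relate the elements with equal tops. To compute $s^0$, apply $s$ in
$\algT^\ell\times\algD$ and then reset the tag to $*$ if the top is not $\tupl*$.
Resetting fixes the members of $C$, so the operations $s^0$ satisfy the linear
equations of $N$.

Let $\sigma$ rotate tops one place to the left. Since $\ell$ is prime, there is a
map $\omega$ from the nonconstant tops to $\zet_\ell$ with
$\omega(\sigma w)=\omega(w)+1$. Let $s^1$ agree with $s^0$, except when the
resulting top is $\tupl*$ and some argument has a nonconstant top. In that case
$s^1$ returns $(\tupl*,\omega(w))$, where $w$ is the first nonconstant top among
the arguments. This completes the gadget. Let $\algA$ be the algebra that it gives
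for $G$ and $h$.

All entries of a thread have the same top. Call a thread \emph{clean} if this top
is $\tupl*$ and all its tags are $*$.

\begin{lemma}\label{lemClean}
If $h\notin\Sg(G)$, then the threads that are not clean form a subuniverse of
$\algA^n$.
\end{lemma}
\begin{proof}
Only the operations $\hat s$ need attention. Apply $\hat s$ to threads that are
not clean, and suppose that the result has top $\tupl*$. We have to find a tag of
the result that lies in $\zet_\ell$.

Suppose first that some main argument has a nonconstant top. Then the main
arguments do not all have the same top, since by idempotence this would also be
the top of the result. By Lemma~\ref{lemThreads}, $s^1$ is used in some
coordinate, where it produces a tag in $\zet_\ell$.

So assume that all main arguments have constant tops. The tags of the result are
then computed in $\algD$, whatever the value of $\epsilon$. If the first argument
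has top $\tupl*$, then it has a tag in $\zet_\ell$ in some coordinate, and so does
the result.

In the remaining case, the top of the first argument is constant with value in
$\zet_r$. Since the resulting top is $\tupl*$, the symbol $s$ must be $t$, and
some but not all of the other $\ell$ main arguments have top $\tupl*$. Choose one
that does, and a coordinate in which its tag lies in $\zet_\ell$. At least two of
the $\ell+1$ main arguments have tops different from $\tupl*$, and therefore have
tag $*$. So the tags in this coordinate include some but not all members of
$\zet_\ell$, and $t^{\algD}$ returns a member of $\zet_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}(b)]
By Lemma~\ref{lemYes}, it suffices to show that if a term $\tau$ of $\algA$
satisfies~(\ref{eqT2}) and~(\ref{eqT3}), then $h\in\Sg(G)$. Let
$w=(0,1,\dots,r-1,*,\dots,*)\in D_r^\ell$, and put
\[
 c^0=((0,\dots,0),*),\qquad c^j=(\sigma^{j-1}w,*)\quad\text{for }j\in[\ell].
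\]
None of the threads $\tilde c^{\,0},\dots,\tilde c^{\,\ell}$ is clean. By
Lemma~\ref{lemClean}, it is enough to prove that
$v=\tau(\tilde c^{\,0};\tilde c^{\,1},\dots,\tilde c^{\,\ell})$ is clean.

Applying $\sigma$ to the top and the shift to the tag gives a permutation of $C$
that preserves $\theta$ and commutes with all $s^0$ and $s^1$. Acting on the
$C$-component, it is therefore an automorphism of $\algA$. It fixes
$\tilde c^{\,0}$ and permutes $\tilde c^{\,1},\dots,\tilde c^{\,\ell}$ cyclically,
so by~(\ref{eqT2}) it fixes each entry of $v$. Hence the top of $v$ is constant and
all its tags are $*$.

Taking the first entry of the top maps $\algA$ homomorphically onto an algebra on
$D_r$ whose basic operations are projections and operations of $\algT$ with dummy
variables added. In this algebra $\tau$ commutes with the shift and
satisfies~(\ref{eqT3}). The first entry of the top of $v$ is
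$\tau(0;0,1,\dots,r-1,*,\dots,*)$, which is therefore fixed by the shift. So this
entry is $*$, and $v$ is clean.
\end{proof}

The last sentence of Theorem~\ref{thmMain} follows from its two parts, because a
condition containing $M$ implies a cube term whenever $M$ does, and
$\compP\neq\compEXPTIME$.

\section{Conclusion}

Theorem~\ref{thmMain} describes the special conditions whose tractability survives
the addition of further linear idempotent equations. It does not classify the
individual conditions that do not imply a cube term. The longer path conditions
of~\cite{KV} are tractable examples of this kind, and $\TS_3$ is an intractable
one. We do not know whether every special condition has a testing problem that is
either in \compP{} or \compEXPTIME-complete.

Two cases seem to be good tests. One is the existence of a symmetric ternary
term~\cite{KK}. Our proof for $\TS_3$ does not cover it, since the proof uses the
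equation $t(x,x,y)\approx t(x,y,y)$. The other is the class of conditions obtained
by replacing the paths of~\cite{KV} with arbitrary digraphs.

We have not tried to optimize the algorithm of Section~\ref{secAlgorithm}, and its
exponent is large even for $k=2$. A version fast enough to search for minority
terms in practice would be useful.

\end{document}
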